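\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\HH{{\mathfrak H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[Abelian Threefolds and Summands of Jacobians]
{Abelian Threefolds and Direct Summands of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining normal functions with a cochain computation modulo $2$, we show that
a very general complex abelian threefold with a primitive polarization of even
degree is not a direct summand of a product of Jacobians, and that its first
K\"unneth projector is not algebraic with integer coefficients. The examples of
Engel, de Gaay Fortman and Schreieder have dimension at least four. Ours are
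isogenous to Jacobians of curves of genus three.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Beckmann and de Gaay Fortman proved in \cite{BdGF} that products of Jacobians
satisfy the integral Hodge conjecture for one-cycles. Voisin went on to show
that a complex abelian variety $A$ is a direct summand of a product of
Jacobians exactly when this conjecture holds on $A\times\hat A$
(\cite{V2}, Thm.\ 1.4). Here the summand need not be compatible with any
polarization. She called $A$ \emph{split} if the K\"unneth projector onto
$H_1(A,\ZZ)$ is the class of an integral cycle, and proved that direct summands
of products of Jacobians are split. She also suggested that the K\"unneth
projectors may fail to be algebraic when the degree of the polarization is
divisible enough (\cite{V2}, Section 2.1).

Engel, de Gaay Fortman and Schreieder showed that a very general principally
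polarized abelian variety of dimension at least $4$ is not such a direct
summand (\cite{EGFS}, Cor.\ 1.5). For principal polarizations this bound is
sharp, since in dimension at most $3$ every principally polarized abelian
variety is a product of Jacobians \cite{OU}. To our knowledge it has remained
open whether every complex abelian threefold is a direct summand of a product
of Jacobians, and whether every one is split. We show that both questions have
a negative answer.

The integers $n$ for which multiplication by $n$ on $A$ factors through a
product of Jacobians form a non-zero ideal of $\ZZ$. Let $j(A)$ be its positive
generator, so that $j(A)=1$ means that $A$ is a direct summand. Let $\ell$ be
the first Chern class of the Poincar\'e bundle on $A\times\hat A$; then
$\ell^2/2$ is an integral Hodge class. For a threefold $A$ let
$\delta_k\in H^k(A)\otimes H^{6-k}(A)$ be the K\"unneth components of the
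diagonal. A class is called \emph{algebraic} if it is the class of a cycle with
integer coefficients.

\begin{theorem}\label{MainThm}
Let $A$ be a very general complex abelian threefold with a polarization of type
$(1,m',m)$, where $m'$ divides $m$. The following are equivalent:
\begin{itemize}
\item[(i)] $m$ is odd;
\item[(ii)] $j(A)$ is odd;
\item[(iii)] some odd multiple of $\ell^2/2$ is algebraic.
\end{itemize}
If $m$ is even, then moreover every algebraic class $\sum r_k\delta_k$ has
$r_1\equiv r_2 \pmod 2$. In that case $A$ is neither a direct summand of a
product of Jacobians nor split.
\end{theorem}

For example, the quotient of the Jacobian of a very general curve of genus $3$
by a point of order $2$ has type $(1,2,2)$, so it is not a direct summand of any
product of Jacobians. In the appendix we check that $j(A)$ divides
$\gcd(6,m)$. The theorem therefore gives the exact value $j(A)=\gcd(2,m)$
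whenever $3$ does not divide $m$. We do not decide whether $3$ can divide
$j(A)$, and we do not settle the case of abelian surfaces (see
Remark~\ref{surfaces}).

The proof does not use the results of \cite{EGFS}. It measures the divisibility
of a cycle of codimension $2$ by a class of degree $3$ on an open subset, an
idea found in the work of Bloch and Esnault \cite{BE} and of Colliot-Th\'el\`ene
and Voisin \cite{CTV}. The rigidity argument of Lemma~\ref{rigid} is that of
Nori (\cite{Nori}, Section 7.5) and of Keast and Kerr \cite{KK}. Our main step
is to evaluate the class of degree $3$ on real tori in two different ways.

\section{Preliminaries}
Put $X=A\times\hat A$ and $H=H_1(A,\ZZ)$, so that
$\Lambda=H_1(X,\ZZ)=H\oplus H^*$. The polarization is an alternating form
$\theta$ on $H$. We choose a basis $e_1,\dots,e_6$ of $H$, with dual basis
$\epsilon_1,\dots,\epsilon_6$, such that
$$
\theta=\epsilon_1\wedge\epsilon_2+m\,\epsilon_3\wedge\epsilon_4
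+m'\,\epsilon_5\wedge\epsilon_6 .
$$
We write $\theta x=\theta(x,\cdot)\in H^*$. Up to a sign, which plays no role,
$\ell$ is the form $((x,\xi),(y,\eta))\mapsto \eta(x)-\xi(y)$ on $\Lambda$.

A triple $(x,y,\xi)\in H\times H\times H^*$ is \emph{admissible} if $x\neq0$,
if $\xi$ is a non-zero rational multiple of $\theta x$, and if $\xi(y)=0$. Then
$\xi(x)=0$ as well. In the coordinates just chosen we put
$$
Q(x,y,\xi)=\sum_{i=1}^6 x_i\,y_i\,\xi_i .
$$
Let $N\subset H_3(X,\QQ)=\bigwedge^3\Lambda_\QQ$ be the span of the classes
$x\wedge y\wedge\xi$ of admissible triples. For independent $x,y$ with
$\theta(x,y)=0$, the element $(x\wedge y)\otimes\theta x$ is a highest weight
vector of $\bigwedge^2H_\QQ\otimes H^*_\QQ$ for a suitable Borel subgroup of
${\rm Sp}(H_\QQ)$. By Witt's theorem these pairs form one orbit. Hence $N$ and
its dual $V$ are irreducible, of highest weight $\lambda=(2,1,0)$.

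Let $\HH$ be the Siegel space of degree $3$ and let $\Gamma\backslash\HH$ be a
fine moduli space for our type of polarization, with a level structure. We
consider connected varieties $S$ that are finite and \'etale over a dense
Zariski open set $U\subset\Gamma\backslash\HH$. The universal family gives
$\mathcal A\to S$ and $\mathcal X=\mathcal A\times_S\hat{\mathcal A}$. The
inverse image $\HH^\circ\subset\HH$ of $U$ is the complement of a proper
analytic subset, hence is connected. The universal cover $\tilde S$ of $S$ is
therefore a covering of $\HH^\circ$. Over $\tilde S$ we identify all stalks of a
local system by parallel transport.

The space $V$ is a quotient of $H^3(X,\QQ)$. It defines a variation of Hodge
structure of weight $3$ on $S$, with Hodge bundles $F^p$ and connection
$\nabla$. We shall need that
$$
0\longrightarrow F^2\ {\buildrel\nabla\over\longrightarrow}\
F^1\otimes\Omega^1_S\ {\buildrel\nabla\over\longrightarrow}\
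F^0\otimes\Omega^2_S \eqno(1)
$$
is exact. It suffices to check this on the graded complexes
$$
0\to {\rm Gr}^p_F\to {\rm Gr}^{p-1}_F\otimes\Omega^1_S
\to {\rm Gr}^{p-2}_F\otimes\Omega^2_S \qquad (p\geq2).
$$
At a point of $S$ the tangent space is the abelian nilradical
$\mathfrak n=\mathfrak{sp}^{-1,1}$ of a Siegel parabolic subalgebra. The sum of
the graded complexes over all $p$ is the beginning of the complex that computes
$H^*(\mathfrak n,V_\CC)$. The only simple root in $\mathfrak n$ is
$\alpha=(0,0,2)$. By Kostant's theorem (\cite{Kostant}, Thm.\ 5.14), the groups
$H^0(\mathfrak n,V_\CC)$ and $H^1(\mathfrak n,V_\CC)$ are irreducible under the
Levi factor $\mathfrak{gl}_3$, with highest weights
$$
\lambda=(2,1,0)\qquad\text{and}\qquad
\lambda-(\langle\lambda,\alpha^\vee\rangle+1)\alpha=(2,1,-2).
$$
The weights in the $p$-th complex have coordinate sum $3-2p$. So $H^0$ occurs
only for $p=0$ and $H^1$ only for $p=1$, and (1) is exact.

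\section{The Proof}
The main point is that (iii) implies (i). We shall deduce it from the following
statement, which holds for every type of polarization.

\begin{proposition}\label{keyprop}
If an odd multiple of $\ell^2/2$ is algebraic for very general $A$, then there
is a linear map $\phi\colon\bigwedge^3\Lambda_\QQ\to\CC$ such that
$$
\phi(x\wedge y\wedge\xi)\ \in\ Q(x,y,\xi)+2\ZZ \eqno(2)
$$
for every admissible triple $(x,y,\xi)$.
\end{proposition}

Suppose that $n\ell^2/2$ is algebraic, with $n$ odd. Relative Hilbert schemes
have countably many components, so there are an $S$ as above and a cycle
$\mathcal W$ of codimension $2$ on $\mathcal X$ whose class on each fibre is
$n\ell^2/2$. Let $\mathcal D$ and $\mathcal D'$ be divisors of rational sections
of the Poincar\'e bundle on $\mathcal X$, without common components. Put
$$
\mathcal Z=n\,\mathcal D\cdot\mathcal D'-2\,\mathcal W,\qquad
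\mathcal Y=(|\mathcal D|\cap|\mathcal D'|)\cup|\mathcal W|,\qquad
\mathcal Y'=|\mathcal D|\cup|\mathcal W| .
$$
After shrinking $U$ we may assume that all components of these sets are flat
over $S$, and that the triple $(\mathcal X,\mathcal Y',\mathcal Y)$ is
topologically locally trivial over $S$ (cf.\ \cite{Verdier}). We denote the
fibres by $X,Z,Y,Y'$, and so on. Thus $Y\subset Y'$, and $Y$ has codimension
$2$ in $X$.

The cycle $Z$ is homologous to zero, so we can choose
$$
\psi\in H^3(X\setminus Y,\ZZ)\qquad\text{with}\qquad
\partial\psi=[Z]\in H^4(X,X\setminus Y;\ZZ).
$$
The class $[Z]$ is invariant under monodromy, and $H^3(X,X\setminus Y)=0$. Hence
$\gamma\psi-\psi$ lies in $H^3(X,\ZZ)$ for every $\gamma\in\pi_1(S)$. The
proposition will follow from three lemmas about $\psi$.

\begin{lemma}\label{rigid}
There is a linear map $\phi_0\colon N\to\CC$ such that
$(\gamma\psi-\psi)|_N=\gamma\phi_0-\phi_0$ for all $\gamma\in\pi_1(S)$.
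\end{lemma}

\begin{proof}
The class $\psi$ is dual to a chain with boundary $Z$. Integration over this
chain defines $v(s)\in H^3(X_s,\CC)/F^2H^3(X_s)$ for $s\in\tilde S$. This is a
lift of the normal function of $\mathcal Z$, and $\gamma v-v$ is the image of
$\gamma\psi-\psi$. By Griffiths' theorem $v$ is holomorphic, and the derivative
of any local holomorphic lift lies in $F^1H^3\otimes\Omega^1$ (cf.\ \cite{V1},
Section 7.2).

Project $v$ to the quotient variation $V$ and let $\tilde v$ be a local lift.
The form $\nabla\tilde v\in F^1\otimes\Omega^1$ is closed. By (1) it equals
$\nabla f$ for a unique local section $f$ of $F^2$. So $\tilde v-f$ is the unique
flat local lift, and these lifts glue to a constant $\phi_0\in V_\CC$ on
$\tilde S$. The difference of $(\gamma\psi-\psi)|_N$ and $\gamma\phi_0-\phi_0$ is
a flat section of $F^2$, and it vanishes by (1).
\end{proof}

By a \emph{torus of type} $(x,y,\xi)$ we mean a continuous map
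$\tau\colon(S^1)^3\to X\setminus Y'$ that sends the three coordinate loops to
loops with classes $x,y,\xi$ in $\Lambda$. We write $\psi(\tau)$ for the value of
$\psi$ on its fundamental class.

\begin{lemma}\label{tori}
For every admissible triple with $x,y$ linearly independent there is a torus
$\tau$ of type $(x,y,\xi)$ with $\psi(\tau)=\phi_0(x\wedge y\wedge\xi)$.
\end{lemma}

\begin{proof}
By local triviality it is enough to find $\tau$ in the fibre over some point of
$\tilde S$.

We first choose a degeneration. Extend $v_1=y$, $v_2=x$ to a symplectic basis
$v_1,v_2,v_3,w_1,w_2,w_3$ of $H_\QQ$, in which the $v_i$ span a Lagrangian
subspace $L$. We describe a point of $\HH$ by the period matrix $\Omega$ for
which $w_i=\sum_j\Omega_{ij}v_j$. The matrices $\Omega_0+\sqrt{-1}\,I$ with
$\Omega_0$ rational and symmetric lie in no proper analytic subset, so one of
them lies in $\HH^\circ$. Replacing $w_i$ by $w_i-\sum_j(\Omega_0)_{ij}v_j$, we
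may assume that the curve $\{zI:{\rm Im}\,z>0\}$ meets $\HH^\circ$.

Put $E_z=\CC/(\ZZ+z\ZZ)$, and choose $k\geq1$ with all $kv_i,kw_i\in H$. Along
this curve there is an isogeny $E_z^3\to A_z$ that sends the periods $1,z$ of the
$i$-th factor to $kv_i,kw_i$. Together with the polarization it gives an isogeny
$$
\pi\colon E_z^6\longrightarrow X_z ,
$$
which sends the periods $1$ of the six factors to
$kv_1,kv_2,kv_3,k\theta v_1,k\theta v_2,k\theta v_3$. All this descends to a
modular curve $C$ of sufficiently divisible level. Over $C$ the family $A_z$ is
a quotient of the cube of the universal elliptic curve by a finite subgroup
scheme, so the map $C\to\Gamma\backslash\HH$ and the isogeny $\pi$ are algebraic.

Only finitely many points of $C$ map outside $U$. Hence a half-plane
${\rm Im}\,z>R$ lies in $\HH^\circ$, and we lift it to $\tilde S$. Its image in
the algebraic curve $C\times_{\Gamma\backslash\HH}S$ is a punctured disc around a
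point at infinity of a component $C'$. This disc has a coordinate
$t=\exp(2\pi\sqrt{-1}\,z/h)$ for some integer $h\geq1$.

Next we find a compact torus that avoids the bad sets. Let $E_z^{(1)}$ be the
first factor of $E_z^6$ and put
$$
B_z=\pi^{-1}(Y')\ \cup\ \bigl(\pi^{-1}(Y)+E_z^{(1)}\bigr).
$$
Since $Y$ has codimension $2$, this is a proper closed subset of $E_z^6$. It
varies algebraically over $C'$. Write $E_z=\CC^*/q^\ZZ$ with $q=t^h$. We claim
that there are radii $\rho_i$ such that the image $K_z\subset E_z^6$ of
$$
K=\{u\in(\CC^*)^6:\ |u_i|=\rho_i \text{ for all } i\}
$$
is disjoint from $B_z$ for all small $t\neq0$.

Let $f(u,q)$ be the Weierstrass function $(2\pi\sqrt{-1})^{-2}\wp$, multiplied by
the quotient of the normalized Eisenstein series of weights $4$ and $6$. It has
weight $0$, so it is a rational function on the universal elliptic curve. As
$q\to0$ it tends to $1/12+u/(1-u)^2$, uniformly on compact subsets of
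$\CC^*\setminus\{1\}$. Since $\dim B_z\leq5$, there is a non-zero polynomial $P$
in six variables over $\CC(C')$ such that, for small $t\neq0$, the function
$P(f(u_1,q),\dots,f(u_6,q))$ vanishes on $B_z$ wherever the $f(u_i,q)$ are finite.
Multiply $P$ by a power of $t$ so that its coefficients are holomorphic at $t=0$
and do not all vanish there. As $t\to0$ our function then tends to a non-zero
rational function of $u$, with poles only along the divisors $u_i=1$. Choose the
$\rho_i>1$ so that on $K$ one monomial of its numerator is larger in absolute
value than all the others together. The limit has no zero on the compact set
$K$, and the claim follows.

Finally we use the monodromy. Let $G\subset K$ be a $2$-torus on which $u_2$ and
$u_5$ vary and the other coordinates are fixed, and let $G_z$ be its image in
$E_z^6$. By the definition of $B_z$, the set $E_z^{(1)}+G_z$ is disjoint from
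$\pi^{-1}(Y)$. We thus get a map
$$
H_1(E_z,\QQ)\longrightarrow H_3(X_z\setminus Y,\QQ),\qquad
c\longmapsto[c]=\pi_*(c\times G_z).
$$
The construction depends only on $t$, so this map commutes with the monodromy
around $t=0$. The image of $[c]$ in $H_3(X,\QQ)$ has the form
$c'\wedge x\wedge\theta x$ with $c'\in\langle v_1,w_1\rangle$. As
$\theta(x,c')=0$, it lies in $N$. By Lemma~\ref{rigid} the linear form
$c\mapsto\psi([c])-\phi_0([c])$ is invariant under the monodromy. The monodromy
sends the period $z$ to $z+h$, so this form vanishes on the period $1$.

Now $\pi(K_z)$ is a translate of the real subtorus of $X_z$ whose rational first
homology is $L\oplus\theta L$, and it is disjoint from $Y'$. Since $x,y,\xi$ lie
in $\Lambda\cap(L\oplus\theta L)$, it contains a torus $\tau$ of type
$(x,y,\xi)$. The class $[1]$ is represented by a cycle in $\pi(K_z)$, and in
$H_3(\pi(K_z),\QQ)$ this cycle is a non-zero multiple of $\tau$. Hence
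$\psi-\phi_0$ vanishes on $\tau$.
\end{proof}

\begin{lemma}\label{mod2}
There is a class $\chi\in H^3(X,\FF_2)$ such that
$$
\psi(\tau)\equiv Q(x,y,\xi)+\chi(x\wedge y\wedge\xi)\pmod 2
$$
for every torus $\tau$ whose type $(x,y,\xi)$ is admissible.
\end{lemma}

\begin{proof}
All cochains have coefficients in $\FF_2$. Let $\beta$ be the $2$-cocycle
$((x,\xi),(y,\eta))\mapsto\eta(x)$ of the group $\Lambda$. By
Lemma~\ref{cochain} of the appendix there is a $3$-cochain $\kappa$ of $\Lambda$
with $d\kappa=\beta\cup\beta$ and
$$
\sum_{\sigma\in\mathfrak S_3}\kappa(g_{\sigma1},g_{\sigma2},g_{\sigma3})
=Q(x,y,\xi) \eqno(3)
$$
for every admissible $(g_1,g_2,g_3)=(x,y,\xi)$.

Choose a lift of each point of $X$ to the universal cover. Every path in $X$
then determines an element of $\Lambda$, which for a loop is its homology class.
Evaluating on the consecutive edges of a singular simplex turns cochains of
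$\Lambda$ into singular cochains of $X$, compatibly with $d$ and $\cup$. In this
way $\beta$ represents $\ell$ modulo $2$.

The class $[D]\in H^2(X,X\setminus Y')$ maps to $\ell$. It is therefore
represented by a cocycle $\beta+dc$ that vanishes on $X\setminus Y'$, where $c$ is
a $1$-cochain on $X$. Since $n$ is odd and $W$ is supported in $Y'$, the class of
$Z$ in $H^4(X,X\setminus Y';\FF_2)$ is $[D]\cup\ell$. It is represented by
$$
(\beta+dc)\cup\beta=d(\kappa+c\cup\beta).
$$
So $\kappa+c\cup\beta$ restricts to a cocycle on $X\setminus Y'$, and its class
has the same coboundary as $\psi$. The two classes differ by the restriction of
some $\chi\in H^3(X,\FF_2)$.

The fundamental class of $(S^1)^3$ is the sum of six simplices, whose
consecutive edges are the coordinate loops $\gamma_1,\gamma_2,\gamma_3$ in the
six possible orders. By (3) the value of $\kappa$ on $\tau$ is $Q(x,y,\xi)$. The
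value of $c\cup\beta$ is
$$
c(\tau\gamma_1)\,\ell(y,\xi)+c(\tau\gamma_2)\,\ell(x,\xi)
+c(\tau\gamma_3)\,\ell(x,y),
$$
and all three values of $\ell$ are zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyprop}]
Extend $\phi_0$ linearly to $\bigwedge^3\Lambda_\QQ$, lift $\chi$ to
$\tilde\chi\in H^3(X,\ZZ)$, and put $\phi=\phi_0-\tilde\chi$. If $x$ and $y$ are
independent, then (2) follows from Lemmas \ref{tori} and \ref{mod2}. Otherwise
$x=ax'$ and $y=bx'$ with $x'\in H$ and $a,b\in\ZZ$. Then $x\wedge y=0$, and
$Q(x,y,\xi)\equiv ab\,\xi(x')=0$ modulo $2$.
\end{proof}

The type of the polarization enters only in the next step.

\begin{proposition}\label{parity}
If there is a linear map $\phi$ satisfying {\rm(2)}, then $m$ is odd.
\end{proposition}

\begin{proof}
We take $\xi$ in the span of $\epsilon_1,\dots,\epsilon_4$ and $y$ in the span of
$e_1,\dots,e_4$. Put
$$
\xi^\sharp=m(\xi_1e_2-\xi_2e_1)+(\xi_3e_4-\xi_4e_3),
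$$
so that $\theta\xi^\sharp=-m\xi$. The complex polynomial
$$
\mu(\xi,y)=\phi(\xi^\sharp\wedge y\wedge\xi)-Q(\xi^\sharp,y,\xi)
$$
is quadratic in $\xi$ and linear in $y$. By (2) it takes values in $2\ZZ$ at all
integral points with $\xi(y)=0$. Let $\mu_i$ be its coefficient of $\xi_i^2y_i$,
and for $i\neq j$ let $\mu_{ij}$ be its coefficient of $\xi_i\xi_jy_j$.
Congruences below are in $\CC/2\ZZ$.

Evaluating at $(\epsilon_i,e_k)$ and $(\epsilon_i+\epsilon_j,e_k)$ with
$k\neq i,j$ shows that all the other coefficients are even integers. For
distinct $i,j,k$ we then find
\begin{align*}
0&\equiv\mu(\epsilon_i+\epsilon_j,\,e_i-e_j)
\equiv(\mu_i-\mu_{ij})-(\mu_j-\mu_{ji}),\\
0&\equiv\mu(\epsilon_i+\epsilon_j+\epsilon_k,\,e_j-e_k)
-\mu(\epsilon_j+\epsilon_k,\,e_j-e_k)\equiv\mu_{ij}-\mu_{ik}.
\end{align*}
Hence
$$
\mu_1-\mu_{12}\equiv\mu_1-\mu_{13}\equiv\mu_3-\mu_{31}\equiv\mu_3-\mu_{34}.
\eqno(4)
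$$

We compute both ends of (4). If the variables with indices $3$ and $4$ are set to
zero, then $\xi^\sharp\wedge y=-m(\xi_1y_1+\xi_2y_2)\,e_1\wedge e_2$. So the term
of $\mu$ involving $\phi$ contributes equally to $\mu_1$ and $\mu_{12}$. For the
same reason it contributes equally to $\mu_3$ and $\mu_{34}$. On the other hand
$$
Q(\xi^\sharp,y,\xi)=m\,\xi_1\xi_2(y_2-y_1)+\xi_3\xi_4(y_4-y_3).
$$
Therefore $\mu_1-\mu_{12}=m$ and $\mu_3-\mu_{34}=1$, and (4) says that $m$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Propositions \ref{keyprop} and \ref{parity} show that (iii) implies (i). Since
$j(A)$ divides $m$ (Proposition~\ref{upper}), (i) implies (ii).

Assume (ii). Choose a product of Jacobians $J$ and homomorphisms
$f\colon A\to J$ and $g\colon J\to A$ such that $gf$ is multiplication by an odd
integer $n$. On an abelian variety, the divisor classes $D$ for which $D^2/2$ is
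algebraic form a group, and this property is preserved by pull back. The theta
divisor $\Theta$ of a Jacobian has the property by Poincar\'e's formula. Up to
sign, the Poincar\'e class $\ell_J$ on $J\times\hat J\cong J\times J$ is the sum
over the factors of $J$ of the classes
$(p_1+p_2)^*\Theta-p_1^*\Theta-p_2^*\Theta$. So $\ell_J^2/2$ is algebraic. As
$(f\times\hat g)^*\ell_J=n\ell$, the class $n^2\ell^2/2$ is algebraic, which
is (iii).

Now let $m$ be even and let $\sum r_k\delta_k$ be algebraic. Choose
$\zeta\in K_0(A\times A)$ whose Chern character is this class plus terms of
higher degree. Let $\mathcal P$ be the Poincar\'e bundle and put
$$
\zeta'=p_{13!}(p_{12}^*\zeta\otimes p_{23}^*\mathcal P)\in K_0(A\times\hat A),
$$
where the $p_{ij}$ are the projections from $A\times A\times\hat A$. By the
Grothendieck-Riemann-Roch theorem, ${\rm ch}(\zeta')$ is $\sum r_k\ell^k/k!$ plus
terms in the spaces $H^a(A)\otimes H^b(\hat A)$ with $a>b$. It follows that
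$$
c_2(\zeta')=\tfrac12\,{\rm ch}_1(\zeta')^2-{\rm ch}_2(\zeta')
=(r_1^2-r_2)\,\ell^2/2+\omega_{31}+\omega_{40},
$$
with integral Hodge classes $\omega_{ab}\in H^a(A)\otimes H^b(\hat A)$.
Restricting to $A\times\{0\}$ shows that $\omega_{40}$ is algebraic. The Hodge
group of $A$ is ${\rm Sp}(H_\QQ)$, and $H_\QQ$ occurs once in
$\bigwedge^3H_\QQ$, so $\omega_{31}$ is a rational multiple of $\theta\cdot\ell$.
This class is indivisible, because its coefficient of
$(\epsilon_1\wedge\epsilon_2\wedge\epsilon_3)\otimes e_3$ is $\pm1$. So
$\omega_{31}$ is algebraic too, and hence so is $(r_1^2-r_2)\,\ell^2/2$. Since
(iii) fails, $r_1\equiv r_2\pmod 2$. In particular $\delta_1$ and its transpose
$\delta_5$ are not algebraic, and $A$ is not split.
\end{proof}

\begin{remark}\label{surfaces}
In the proof that (iii) implies (i), dimension $3$ is needed only for the
exactness of (1). For abelian surfaces one has $\lambda=(2,1)$ and
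$\langle\lambda,\alpha^\vee\rangle=1$. Then $H^1(\mathfrak n,V_\CC)$ occurs for
$p=2$, and the proof of Lemma~\ref{rigid} does not apply.
\end{remark}

\section{Appendix}
\subsection{A cochain identity}
A $k$-cochain of $\Lambda$ is a function $\Lambda^k\to\FF_2$. Let $a_i$ and $b_i$
be the coordinates on $\Lambda$ given by $a_i(x,\xi)=x_i$ and $b_i(x,\xi)=\xi_i$,
so that $\beta=\sum_i a_i\cup b_i$. We write $fh$ for the pointwise product of two
coordinates. It is a $1$-cochain (Steenrod's $\cup_1$-product of $f$ and $h$), and
modulo $2$ we have
$$
df=0,\qquad d(fh)=f\cup h+h\cup f,\qquad d\tbinom f2=f\cup f. \eqno(5)
$$

\begin{lemma}\label{cochain}
There is a $3$-cochain $\kappa$ with $d\kappa=\beta\cup\beta$ that satisfies
{\rm(3)} whenever $\xi(x)=\xi(y)=0$.
\end{lemma}

\begin{proof}
Put $\kappa=\sum_i\kappa_i+\sum_{i<j}\kappa_{ij}$, where
\begin{align*}
\kappa_i&=a_i\cup(a_ib_i)\cup b_i+\tbinom{a_i}2\cup b_i\cup b_i,\\
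\kappa_{ij}&=a_i\cup(b_ia_j)\cup b_j+(a_ia_j)\cup b_i\cup b_j
+a_j\cup a_i\cup(b_ib_j)+a_j\cup(a_ib_j)\cup b_i .
\end{align*}
By (5) the coboundaries telescope to
$$
d\kappa_i=a_i\cup b_i\cup a_i\cup b_i,\qquad
d\kappa_{ij}=a_i\cup b_i\cup a_j\cup b_j+a_j\cup b_j\cup a_i\cup b_i .
$$
So $d\kappa=\beta\cup\beta$.

The terms $\binom{a_i}2\cup b_i\cup b_i$ are symmetric in two arguments and
contribute nothing to the left side of (3). Put $\bar a_i=b_i$ and
$\bar b_i=a_i$. Among the other terms there is exactly one for each unordered
pair $\{f,h\}$ of distinct coordinates, and it is the cup product of $fh$,
$\bar f$ and $\bar h$ in some order. The left side of (3) is therefore the sum,
over the three cyclic permutations of $(g_1,g_2,g_3)$, of
$$
\sum_{f\neq h}f(g_1)\,h(g_1)\,\bar f(g_2)\,\bar h(g_3)
=\ell(g_1,g_2)\,\ell(g_1,g_3)+\sum_f f(g_1)\,\bar f(g_2)\,\bar f(g_3),
$$
where the first sum runs over ordered pairs. The values of $\ell$ vanish by
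assumption. In the last sum $\bar f(g_2)\bar f(g_3)$ is zero unless $g_2,g_3$ are
$x,y$ and $\bar f$ is one of the $a_i$. What remains is $\sum_i\xi_ix_iy_i$.
\end{proof}

\subsection{An upper bound for $j(A)$}
The following is a direct consequence of known results.

\begin{proposition}\label{upper}
If a complex abelian threefold $A$ has a polarization of type $(1,m',m)$, then
$j(A)$ divides both $m$ and $6$.
\end{proposition}

\begin{proof}
If an isogeny $B\to B'$ has kernel killed by $k$, then $j(B)$ divides $k\,j(B')$.
There is an isogeny with kernel $\ZZ/m'\times\ZZ/m$ from $A$ to a principally
polarized threefold, and the latter is a product of Jacobians \cite{OU}. So
$j(A)$ divides $m$.

By \cite{ADFIO}, a general principally polarized abelian sixfold $(B,\Theta)$ is
a Prym-Tyurin variety of exponent $6$. Hence $6\,\Theta^5/5!$ is algebraic on it,
and by specialization on every principally polarized sixfold. Write this class as
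$\sum\pm[C_i]$, with smooth curves $C_i$ mapping to $B$. With these signs, the
composite $B\cong\hat B\to\prod J(C_i)\to B$ is multiplication by $\pm6$ (cf.\ the
proof of \cite{V2}, Prop.\ 2.1). So $j(B)$ divides $6$.

Let $p$ be a prime and let $\omega$ be an ample class on $X=A\times\hat A$. Since
$\ell$ is unimodular, $\ell+p^k\omega$ is a polarization of degree prime to $p$
for large $k$. Thus $X$ has an isogeny of degree prime to $p$ to a principally
polarized sixfold. This holds for every $p$, so $j(X)$ divides $6$. Finally $j(A)$
divides $j(X)$.
\end{proof}

\end{document}
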